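\documentclass[12pt]{article}
\usepackage{times,amssymb,amsmath,amsthm}
\newcommand{\E}{{\bf E}}
\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Ent}{{\bf Ent}}
\newcommand{\var}{{\bf Var}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Cyl}{{\rm Cyl}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A Logarithmic Sobolev Inequality on Loop Spaces over Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
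\maketitle

\begin{abstract}
We study hypoelliptic Brownian motion on a Carnot group, conditioned to return to its starting point. For every such group, of any rank and step, we prove that the loop measure satisfies a logarithmic Sobolev inequality with no potential and no weight. In particular the Ornstein--Uhlenbeck operator on the horizontal loop space has a spectral gap. An example is Wiener measure conditioned on the vanishing of all iterated integrals up to a given order. The proof cuts a loop into blocks at random, self-adjusting scales. The number of blocks bounds the entropy, and a Liouville theorem together with the dilations of the group bounds the number of blocks.
\end{abstract}

\section{Introduction}

A probability measure $\mu$ satisfies a logarithmic Sobolev inequality for a gradient $\nabla$ if
$$\Ent_\mu(F^2):=\int F^2\log\frac{F^2}{\int F^2d\mu}\,d\mu\le C\int|\nabla F|^2d\mu .$$
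This implies the Poincar\'e inequality with constant $C/2$, and so a spectral gap. Gross \cite{Gross75} proved it for Gaussian measures in any dimension. It therefore survives when Wiener measure is conditioned on linear constraints. Loop spaces are the basic test of what happens under non-linear constraints.

On loop spaces the inequality has usually come with an extra term. Gross \cite{Gross91}, for compact groups, and Gong--Ma \cite{GM}, for compact manifolds, add a potential. Aida \cite{Aida00} puts an unbounded weight in front of the gradient. Chen, Li and Wu \cite{CLW} deduced from Aida's inequality a Poincar\'e inequality for loops in hyperbolic space, and Aida \cite{Aida14} treated a wider class of manifolds with a pole. Some assumption is needed, since Eberle \cite{Eberle} found compact simply connected manifolds whose loop space has no spectral gap.

All these results concern elliptic diffusions. For hypoelliptic ones there are functional inequalities on the unpinned path space \cite{CGT,FKLLR}, and the bridge has been studied as a process \cite{Li}. We know of no earlier Poincar\'e or logarithmic Sobolev inequality for a sub-Riemannian bridge measure, even on the Heisenberg group.

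\medskip
{\bf The state space.}
Carnot groups are the tangent models of sub-Riemannian geometry. Brownian motion $\gamma$ on such a group is the lift of a Euclidean Brownian motion $w$, and the loop space is the subset of Wiener space on which $\gamma_1$ is the identity. It is cut out by finitely many polynomial equations in $w$. On the Heisenberg group it consists of the planar loops with zero L\'evy area. On the free nilpotent group of step $\ell$ it consists of the paths whose iterated integrals of orders $1,\dots,\ell$ all vanish. As for any submanifold of Wiener space \cite{AM}, the gradient $\nabla$ is the tangential part of the Malliavin derivative. On a compact group the same recipe gives the gradient used in \cite{Gross91}.

\medskip
{\bf Main Results.}
We prove in Theorem \ref{main} that on every Carnot group the Brownian loop measure $\mu$ satisfies
$$\Ent_\mu(F^2)\le C\int|\nabla F|^2d\mu ,$$
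where $C$ depends only on the group and its horizontal metric. The spectral gap and hypercontractivity follow. Nothing is assumed about the step, the cut locus or abnormal curves. The constant comes from a compactness argument and is not explicit.

As in \cite{CLW}, we first prove a weak inequality involving the supremum norm and then improve it by truncation (see also \cite{BCLS}). The route to the weak inequality is different, and it adapts several known ideas. We use Nummelin's splitting \cite{Nummelin}, and local limits in the manner of Guo--Papanicolaou--Varadhan \cite{GPV}. Irreducibility is deduced from connectedness, as in \cite{Gross93,Aida04}. Our use of dilations is a probabilistic counterpart of the argument that normal geodesics in a Carnot group cannot close up \cite{LP}.

\section{The Setting and the Available Arguments}

\subsection{The Horizontal Path Spaces}

Let $\g=V_1\oplus\dots\oplus V_\ell$ be a Lie algebra with $[V_1,V_j]=V_{j+1}$ and $V_{\ell+1}=0$, where $V_1=\R^d$ is Euclidean. We identify the simply connected group $G$ with $\g\cong\R^D$ by the exponential map. The identity is then $0$, and Lebesgue measure is bi-invariant. The dilation $\delta_a$ multiplies $V_j$ by $a^j$. It is an automorphism with Jacobian $a^Q$, where $Q=\sum j\dim V_j$. Let $x:G\to V_1$ be the projection, which is a homomorphism, and let $\|g\|$ be the Carnot--Carath\'eodory distance from $0$.

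Let $\cP$ be the space of continuous paths $\gamma:[0,1]\to G$ starting at $0$, with the uniform topology. Write $w=x(\gamma)$. Let $P$ be the law, on $[0,1]$ or on $[0,\infty)$, of the solution of $d\gamma=\gamma\circ dw$ driven by standard Brownian motion. Expectation under $P$ is written $\E$. The density $p_t$ of $\gamma_t$ is smooth, positive, bounded and symmetric, and $p_t=t^{-Q/2}p_1\circ\delta_{1/\sqrt t}$; see \cite{VSC}. The rescaled pieces
$$\gamma^{\tau,s}_t=\delta_{1/\sqrt s}(\gamma_\tau^{-1}\gamma_{\tau+st})$$
again have law $P$. The {\it loop measure} $\mu$ is $P$ conditioned on $\gamma_1=0$. Its restriction to $[0,t]$, for $t<1$, has density $p_{1-t}(\gamma_t)/p_1(0)$ with respect to $P$.

The Cameron--Martin space $H$, with $|h|^2=\int_0^1|\dot h|^2dt$, acts on $\cP$ by
$$(\gamma+h)_t=u_t\gamma_t,\qquad u_t^{-1}\dot u_t=\Ad_{\gamma_t}\dot h_t,\quad u_0=0 .$$
This action is jointly continuous, and polynomial in $h$ of degree at most $\ell$. Under $P$ it is the usual shift of $w$ by $h$. We identify $h$ with its horizontal lift $0+h$. The derivative of the action is
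\begin{equation}\label{der}
(D_h\gamma_t)\gamma_t^{-1}=\int_0^t\Ad_{\gamma_s}\dot h_s\,ds .
\end{equation}
The tangent space at $\gamma$ is $\T_\gamma=\{h\in H: D_h\gamma_1=0\}$. Let $\Cyl$ consist of the functions $f(\gamma_{t_1},\dots,\gamma_{t_k})$ with $f$ smooth and bounded, and with derivatives of polynomial growth. For $F\in\Cyl$ define $\nabla F(\gamma)\in\T_\gamma$ and $\cE$ by
$$\langle\nabla F,h\rangle=D_hF\quad(h\in\T_\gamma),\qquad \cE(F)=\int|\nabla F|^2d\mu .$$
The rotations $\gamma_t\mapsto\gamma_a^{-1}\gamma_{(a+t)\bmod 1}$ of a loop preserve $\mu$, $\Cyl$ and the length of the gradient.

Let $H_m\subset H$ be the space of piecewise linear paths on the grid of mesh $2^{-m}$. Let $\Pi_m$ be interpolation on this grid, and put $H_*=\bigcup H_m$. Under $P$, the vector $\Pi_mw$ is standard Gaussian in $H_m$ and independent of the path $\gamma-\Pi_mw$. The same holds for the projection $\Pi_U$ onto any subspace $U\subset H_m$.

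A path is {\it regular} if $h\mapsto D_h\gamma_1$ is onto, and {\it $m$-regular} if this map is onto from $H_m$. A regular path is $m$-regular for large $m$. By (\ref{der}), regularity means that the spaces $\Ad_{\gamma_t}V_1$ span $\g$. Almost every path is regular. Indeed the span of all the $\Ad_gV_1$ is an ideal containing $V_1$, so it is $\g$. Hence $\sum_{i\le D}\Ad_{g_i}V_1=\g$ outside a proper algebraic subset of $G^D$.

\subsection{Results Quoted from the Literature}

\begin{itemize}
\item[(A)] \cite{Gross75} We have $\Ent_P(F^2)\le2\E|DF|^2$ for $F$ in the Malliavin space ${\mathbb D}^{1,2}$, which contains the bounded $H$-Lipschitz functions. The Euclidean form of this inequality gives, for a probability density $\phi$ on $\R^D$ and $\eta>0$,
$$\int\phi\log\phi\le\eta^2\int\frac{|\nabla\phi|^2}{\phi}+D\log\frac1\eta .$$

\item[(B)] Let $f\in{\mathbb D}^{1,2}$ be a probability density with $D_hf=f\int b_t\cdot\dot h_t\,dt$. Let $\tau$ be a stopping time of a filtration in which $w$ is a Brownian motion. The relative entropy of $fP$ on $\F_\tau$ is at most $\frac12\E[f\int_0^\tau|b_t|^2dt]$. This follows from the Clark--Ocone and It\^o formulas, as in \cite{CHL}.

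\item[(C)] For real $b,c$, the path $\gamma+b\Pi_mw+c\Pi_Mw$ tends to $\delta_{1+b+c}\gamma$ in $\cP$, in probability, as $m,M\to\infty$. This is a case of the continuity of lifts of Gaussian processes \cite[Ch.~15]{FV}: the joint covariance of the two driving processes has bounded two-dimensional $1$-variation, and the variance of their difference tends to $0$. The paths are polynomial in $(b,c)$, so the convergence is locally uniform in $(b,c)$.

\item[(D)] \cite{KPP} Let $\Delta$ be the sub-Laplacian. Every non-negative solution of $\partial_tu+\frac12\Delta u=0$ on $(0,\infty)\times G$ has the form
$$u(t,g)=\int_{V_1}e^{v\cdot x(g)-|v|^2t/2}\,\pi(dv)$$
for a positive measure $\pi$.

\item[(E)] \cite{Kesten} If $S_l$ are the partial sums of a stationary sequence, then $\limsup S_l/l<0$ almost surely on $\{S_l\to-\infty\}$.

\item[(F)] \cite{Miclo,Wang} Let $\cE$ be a symmetric, conservative, irreducible Dirichlet form on a probability space. If $\Ent(F^2)\le C(\cE(F)+\|F\|_2^2)$ for all $F$, then $\Ent(F^2)\le C'\cE(F)$ for some $C'$.
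\end{itemize}

\subsection{Functions with Zero Gradient}

\begin{lemma}\label{conn}
For $P$-almost every $\gamma$ the following holds. Let $h,h'\in H_*$, and suppose that $\gamma+h$ and $\gamma+h'$ are regular with the same end point $g$. Then, for some $M$, they are joined by a curve of $M$-regular paths in $\gamma+H_M$, all ending at $g$.
\end{lemma}

\begin{proof}
We begin with two deterministic facts. First, let $\mathcal K\subset\cP$ be a compact set of regular paths ending at $g$. They are all $m$-regular for some $m$. For $\eta$ near $\mathcal K$ put $q(k)=(\eta+k)_1$, $k\in H_m$. The Newton flow $\dot k=-dq^*(dq\,dq^*)^{-1}(q(k)-g)$, started at $0$, converges. This gives a continuous {\it correction} $\cR_{\mathcal K}(\eta)\in\eta+H_m$ on a neighbourhood of $\mathcal K$. Its values are $m$-regular and end at $g$, and it fixes the paths that already end at $g$.

Second, two regular paths $\eta,\eta'\in H$ ending at $g$ are joined by an $H$-continuous curve of such paths. Reparametrise $\eta$ so that it arrives early. Then grow a tail that follows $\eta'$ backwards and returns to $g$. The result is a loop followed by $\eta'$. Shrink the loop by dilations and reparametrise. At each stage the image of the path contains that of $\eta$ or of $\eta'$, so the path is regular.

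Now put $y^M=\gamma-\Pi_Mw$. By (C) we may restrict $M$ to a subsequence along which $y^M\to0$ almost surely. Consider the segment $\gamma+u(\Pi_mw-\Pi_Mw)$, $0\le u\le1$, which runs from $\gamma$ to $y^M+\Pi_mw$. Let $d_{m,M}$ be its largest distance from $\gamma$. By (C) and Fatou's lemma, $\inf_m\liminf_Md_{m,M}=0$ almost surely. Fix such a $\gamma$, and let $\cR$ be the correction for $\{\gamma+h,\gamma+h'\}$.

Choose $m$, and a sequence $M\to\infty$, such that the segments translated by $h$ and by $h'$ stay in a fixed closed subset of the domain of $\cR$. Applying $\cR$ joins $\gamma+h$ to
$$\cR(y^M+\Pi_mw+h)=y^M+\eta+o(1),\qquad \eta:=\cR(\Pi_mw+h)\in H_*,$$
where $o(1)$ lies in a fixed finite dimensional space. In the same way $\gamma+h'$ is joined to $y^M+\eta'+o(1)$. Take a curve $\eta_u$ from $\eta$ to $\eta'$ as in the second fact. For $m'$ and $M$ large, the curve $y^M+\Pi_{m'}\eta_u$, with two short segments added, joins our two points. It stays in the domain of the correction for the compact set $\{\eta_u\}$. Applying that correction completes the proof.
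\end{proof}

A {\it test field} is a Borel map $W:\cP\to H_m$, for some $m$, with three properties: $W(\gamma)\in\T_\gamma$; each map $k\mapsto W(\gamma+k)$ is smooth and compactly supported on $H_m$; and both $W$ and
$$d^*W:=\langle\Pi_mw,W\rangle-{\rm div}_{H_m}W$$
are bounded. Integration by parts in $H_m$ gives $\E[D_Wf]=\E[f\,d^*W]$ for $f\in\Cyl$. Test fields on other time intervals are defined by rescaling.

\begin{lemma}\label{erg}
If $f\in L^1(P)$ and $\E[f\,d^*W]=0$ for every test field, then $f$ is almost surely a function of $\gamma_1$.
\end{lemma}

\begin{proof}
Fix $m$. Write $\gamma=y+k$ with $k=\Pi_mw$, and put $q(k)=(y+k)_1$ and $\sigma=dq\,dq^*$. The polynomial vector fields
$$(\det\sigma)h-dq^*({\rm adj}\,\sigma)\,dq\,h,\qquad h\in H_m,$$
take values in $\T_\gamma\cap H_m$, and span it at $m$-regular points. They become test fields when multiplied by a function in $C_c^\infty(H_m)$ and by the indicator of a set of $y$ on which the coefficients of $q$ are bounded. Using countably many such fields, we see that for almost every $y$ they annihilate $k\mapsto f(y+k)$ in the sense of distributions. So near each $m$-regular point this function agrees almost everywhere with a function of $q$. The version $f_m$ of $f$ given by approximate limits along $H_m$ is locally a function of $q$ there.

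Each $m$-regular point of $\gamma+H_m$ thus carries a germ, at its end point, of a function on $G$ modulo null sets. The germ is constant along curves of $m$-regular paths with fixed end point. It does not change when $m$ is increased to $M$, because $f_M=f_m$ almost everywhere on $\gamma+H_m$, for almost every $\gamma$. By Lemma \ref{conn} the germ depends only on the end point.

The germs therefore fit together into a function $\phi_\gamma$ on an open subset of $G$. Neither this function nor its domain changes when $\gamma$ is translated by $H_*$. By Kolmogorov's zero--one law, $\phi_\gamma$ equals a deterministic $\phi$. Since almost every path is regular, $f=\phi(\gamma_1)$.
\end{proof}

\begin{proposition}\label{irr}
The form $(\cE,\Cyl)$ is closable in $L^2(\mu)$. Its closure is a conservative, irreducible Dirichlet form.
\end{proposition}

\begin{proof}
Suppose that $F_j\to F$ and $\nabla F_j\to A$ in $L^2(\mu)$. Given $\gamma|_{[2/3,1]}$, the path on $[0,2/3]$ is a bridge, and its end point has a positive density. A test field does not move the end point, so its integration by parts formula holds under almost every bridge. Hence
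$$\mu[\Xi\,F\,d^*W]=\mu[\Xi\,\langle A,W\rangle]$$
for test fields $W$ on $[0,2/3]$ and bounded functions $\Xi$ of $\gamma|_{[2/3,1]}$. The same is true for test fields on $[1/3,1]$ and functions of $\gamma|_{[0,1/3]}$.

If $F=0$, then $A$ is almost surely orthogonal to every $h\in\T_\gamma$ with $\dot h$ supported in $[0,2/3]$ or in $[1/3,1]$. These vectors span $\T_\gamma$, because the middle third of the loop is regular. So $A=0$, which proves closability. The Markov property follows from the chain rule.

If $A=0$, Lemma \ref{erg} shows that $F$ is a function of $\gamma|_{[2/3,1]}$, and also of $\gamma|_{[0,1/3]}$. The joint law of these two pieces is equivalent to a product measure, so $F$ is constant.
\end{proof}

\subsection{What Is the Obstacle?}

The method of \cite{Aida00,CLW} needs bounds on the Hessian of $\log p_t$ that are available when there is no cut locus. Already on the Heisenberg group the cut locus reaches the base point. The loop space is also singular, since it contains non-regular paths.

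Eberle's example has long loops that are hard to shorten. On a Carnot group every loop can be shortened by a dilation. But dilation is not a Cameron--Martin direction, and it takes $\mu$ to a singular measure. We shall instead dilate only finitely many increments of the loop, by altering selected pieces on which the end point map is well behaved. The selection has to adapt to the local speed of the loop, and also to stretches where it is close to a non-regular path.

\section{A Weak Inequality for the Loop Measure}

Our goal in this section is the following estimate. Constants $C$ depend only on $G$ and may change from line to line.

\begin{proposition}\label{weak}
For each $\eps>0$ there is $C_\eps$ with the following property. If $F\in\Cyl$ and $\lambda\ge1$ satisfy $\mu(F^2)=1$ and $F^2\le e^\lambda$, then
$$\Ent_\mu(F^2)\le C_\eps(\cE(F)+1)+\eps\lambda .$$
\end{proposition}

\subsection{Keys and blocks}

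{\bf Keys.} Choose a regular path $\gamma^*$ in the support of $P$, and a $D$-dimensional space $U\subset H_*$ on which $h\mapsto D_h\gamma^*_1$ is invertible. Write $\gamma=y+k$ with $k=\Pi_Uw$, and put $q_y(k)=(y+k)_1$. The polynomial map $q_y:U\to G$ depends continuously on $y$ and ranges in a finite dimensional space. By the implicit function theorem, the equation $q(k)=g$ has a smooth solution $k(g,q)$ for $g$ in a ball $O$ about $\gamma_1^*$ and $q$ in a ball $\mathcal U$ about $q_{y^*}$. We may assume that $k$ and its derivatives are bounded.

Let $\psi(y)=\psi_1(q_y)\psi_2(\sup_t|y_t|)$, where $\psi_1\in C_c^\infty(\mathcal U)$ and $\psi_2\in C_c^\infty(\R)$ are non-negative and $\psi(y^*)>0$. This function is bounded and $H$-Lipschitz. Normalise it so that $\E\psi^2=1$, and let $\rho$ be the law of $y$ weighted by $\psi^2$. Let $\beta$ be a probability density that is the square of a non-negative function in $C_c^\infty(O)$. A {\it key} is a path
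$$\kappa(g,y)=y+k(g,q_y),\qquad \beta(g)\psi(y)>0 .$$
It ends at $g$, and $\sup_t\|\kappa_t\|<B$ for a constant $B$. Moving $g$ at unit speed moves the key with Cameron--Martin speed at most $C$.

By a change of variables in $U$, the image of $\beta\,dg\otimes\rho$ under $\kappa$ has density at most $C\beta(g)\psi^2(y)$ with respect to $P$. Let $\chi$ be this density multiplied by a constant $\alpha>0$, chosen so that $\chi\le1$. Then $\E\chi=\alpha$. Put
$$\zeta^2=|\nabla\log\beta|^2+|\log\beta| .$$
The function $\beta\zeta^2$ is continuous and vanishes where $\beta$ does. So for each $\eps>0$ we have, on the set of keys,
\begin{equation}\label{chi}
\chi\zeta^2\le\eps+C_\eps\chi,\qquad \chi\le C\psi^2 .
\end{equation}
Moving $y$ in a direction $h$, with $g$ fixed, moves the key in a tangent direction of norm at most $C|h|$. Apply (A) to $\psi\cdot F(\kappa(g,\cdot))$. For each $g$ this gives
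\begin{equation}\label{keyLSI}
\Ent_\rho(F^2)\le C\int\big(|\nabla F|^2+\psi^{-2}F^2\big)\,d\rho .
\end{equation}

\medskip
{\bf Blocks.} A {\it trial} of scale $s$, begun at time $\tau$, inspects $\gamma^{\tau,s}$ on $[0,1]$. If this path reaches distance $B$, the trial stops at that moment and fails. Otherwise it stops at time $\tau+s$ and succeeds with probability $\chi(\gamma^{\tau,s})$, decided by an independent coin.

Set $T_0=0$ and $r_0=1$. The $i$-th {\it block} begins at $T_{i-1}$. It consists of consecutive trials of scales $Kr_{i-1}j^{-4}$, $j=1,2,\dots$, and it ends with the first success, at time $T_i$. Let $L_i$ be its number of trials. The successful trial is a rescaled key $\kappa(g_i,y_i)$ of duration
$$r_i=KL_i^{-4}r_{i-1}.$$
Let $\PP$ be the law of the path and the outcomes, with expectation $\EE$ and filtration $\F_t$. The $L_i$ are geometric with parameter $\alpha$. We fix $K=e\,\EE L_1^4$, so that
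\begin{equation}\label{drift}
\EE\,r_l^{-1}=e^{-l},\qquad \EE\log r_1\ge1 .
\end{equation}

Let $\omega_i$ be the $i$-th block, rescaled so that $r_{i-1}$ becomes $1$. By the strong Markov property the $\omega_i$ are independent and identically distributed. Write $\vartheta$ for the shift of this sequence. We have $\omega_i=(\omega_i^-,g_i)$, where $\omega_i^-$ records the failed trials and $y_i$. The variable $g_i$ has density $\beta$ and is independent of $\omega_i^-$. The times $T_i$ and $r_i$ do not depend on the $g_j$. Since $\sum j^{-2}<2$,
\begin{equation}\label{size}
\text{$\omega_i$ lasts at most $2K$ and stays within distance $2B\sqrt K$ of its start.}
\end{equation}
Let $\Theta_i\in G$ be the increment of $\omega_i$ over its failed trials, and put $\zeta_i=\zeta(g_i)$.

\medskip
{\bf The loop as a chain of blocks.} Fix $F$ and $\lambda$ as in Proposition \ref{weak}. Put $n=2\lceil4\lambda/\alpha^2\rceil$ and $\chi_a=\chi(\gamma^{a/n,1/n})$ for $0\le a<n$.

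Given $(y_0,\omega_1,\omega_2,\dots)$ we build a loop. On $[1/n,1]$ use the increments of the blocks, rescaled by the time factor $1/n$ and cut off at time $1$. On $[0,1/n]$ use the rescaled key $\kappa(g_0,y_0)$, where $g_0$ is the element that closes the loop. Under $\mu$, the increments on $[1/n,1]$ have density $n^{Q/2}p_1(g_0)/p_1(0)$, and given them the first piece is a bridge. Hence $\chi_0\mu$ is the image of the measure
$$c_n\,\beta(g_0)\;\rho\otimes\PP,\qquad c_n=\alpha n^{Q/2}/p_1(0).$$
Let $z=\mu(\chi_0F^2)$, which is at most $1$ and which we assume positive. Define
$$f=z^{-1}c_n\beta(g_0)F^2,\qquad \nu=f\cdot\rho\otimes\PP,\qquad \HH=\nu(\log f),\qquad A=2\nabla F/F .$$
Thus $D_hF^2=F^2\langle A,h\rangle$ for tangent $h$, and $\nu|A|^2\le4\cE(F)/z$. For an interval $J$ write $|A|_J^2=\int_{J\cap[0,1]}|\dot A|^2dt$.

On the loop, key $i$ has duration $s_i=r_i/n$ and occupies $I_i=[t_i-s_i,t_i]$, where $t_i=(1+T_i)/n$. Let
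$$N=\#\{i\ge0:t_i<1\},\qquad \bar N=\nu(N),\qquad \bar\nu(\phi)=\frac1{\bar N}\,\nu\Big[\sum_{i=0}^{N-1}\phi\circ\vartheta^i\Big].$$
The probability measure $\bar\nu$ describes the future as seen from a typical key. Put $\Theta_i'=\Theta_i$ for $i<N$, and let $\Theta'_N$ be the increment of $\omega_N$ up to the cut. The condition that the loop closes is
\begin{equation}\label{close}
\prod_{i=0}^{N-1}\delta_{\sqrt{s_i}}(g_i\Theta'_{i+1})=0 .
\end{equation}

\begin{lemma}\label{book}
\begin{enumerate}
\item[(i)] $\HH\le C\lambda+\log(1/z)$ and $\bar N\le C(\HH+\log n)$.
\item[(ii)] If $\phi\ge0$ depends on $\omega_1,\dots,\omega_j$, then $\bar\nu(\phi)\le\log\EE e^\phi+j\HH/\bar N$.
\item[(iii)] $\nu[\zeta_0^2+\psi(y_0)^{-2}]\le C/z$, and for each $\eps>0$,
$$\nu\Big[\sum_{i=1}^N(\zeta_i^2+\log L_i)\Big]\le\eps\HH+C_\eps\bar N .$$
\end{enumerate}
\end{lemma}

\begin{proof}
We use the entropy inequality $\nu(Z)\le\HH+\log\EE e^Z$.

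(i) The first bound follows from the supremum of $f$. By (\ref{drift}), $\PP(N>l)\le\PP(r_l\le n)\le ne^{-l}$. So $\EE e^{N/2}\le Cn$, which gives the second.

(ii) The event $\{i<N\}$ depends only on $\omega_1,\dots,\omega_i$. Fix a residue class modulo $j$. The product of $e^{\phi\circ\vartheta^i}/\EE e^\phi$ over the $i<N$ in this class is the limit of a positive martingale, so its mean is at most $1$. Apply the entropy inequality and add over the classes.

(iii) The first bound follows from (\ref{chi}). The logarithms are bounded by (ii) with $\phi=\eps^{-1}\log L_1$. Taking $\phi$ to be a small multiple of $L_1$ shows that the mean number of trials in the first $N$ blocks is at most $C(\HH+\bar N)$. Now $f$ is a function of the path, so the coins are still independent of the path under $\nu$. Summing over those trials, we get
$$\nu\Big[\sum_{i=1}^N\zeta_i^2\Big]=\nu\Big[\sum_{\rm trials}\chi\zeta^2\Big],\qquad \bar N=\nu\Big[\sum_{\rm trials}\chi\Big],$$
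and (\ref{chi}) finishes the proof.
\end{proof}

\subsection{Entropy and the number of blocks}

A bounded change of the path just after a key can be cancelled by moving the end point of that key. To use this we keep $g_i$ hidden. Let $\G_0=\sigma(y_0)$ and $\G_i=\sigma(y_0,\omega_1,\dots,\omega_{i-1},\omega_i^-)$. Note that $\{i<N\}\in\G_i$.

\begin{lemma}\label{local}
Let $\tau\le R$ be an $(\F_t)$-stopping time such that $\|\gamma_t\|\le R$ for $t\le\tau$. On $\{i<N\}$, consider the law of $\vartheta^i\omega$ under $\nu(\,\cdot\,|\G_i)$. Its entropy on $\F_\tau$ relative to $\PP$ is at most
$$C_R\,\nu\big[\zeta_i^2+|A|^2_J\,\big|\,\G_i\big],\qquad J=[t_i-s_i,\ t_i+s_i\,\tau\circ\vartheta^i].$$
\end{lemma}

\begin{proof}
Condition on $\G_i$ and rescale so that $s_i=1$. This preserves Cameron--Martin norms. Let $\gamma$ be the increment path after $t_i$, and $T$ the time remaining. Suppose that $i\ge1$, so that $f=f(g_i,\gamma)$. For $h$ with $\dot h$ supported in $[0,T]$, put $Y=\int_0^T\Ad_{\gamma_t}\dot h_t\,dt$.

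By (\ref{der}), the variation $(g_ie^{-uY},\gamma+uh)$ fixes $g_i\gamma_T$ to first order in $u$, and so it fixes $g_0$. It moves the loop in a tangent direction $h-\Lambda Y$, where $\Lambda Y$ acts on key $i$, is linear in $Y$, and satisfies $|\Lambda Y|\le C|Y|$. Regarding $Y$ as a left-invariant vector field in the variable $g_i$, we have
$$D_hf=Yf+f\langle A,h-\Lambda Y\rangle .$$
Since $Y$ does not depend on $g_i$, integration by parts gives
$$D_h\int f\beta\,dg_i=\int\big(\langle A,h-\Lambda Y\rangle-Y\log\beta\big)f\beta\,dg_i .$$
The bracket equals $\int_0^Tb_t\cdot\dot h_t\,dt$, where $|b_t|\le|\dot A_t|+C_R(|A|_{I_i}+\zeta_i)$ for $t\le\tau$. The claim follows from (B) and Jensen's inequality.

For $i=0$ there is no integration. The closing condition itself moves $g_0$ along $-Y$, and the factor $\beta(g_0)$ in $f$ produces the same bracket.
\end{proof}

\begin{proposition}\label{entropy}
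$z\HH\le C\big(z\bar N+\cE(F)+\log n\big)$.
\end{proposition}

\begin{proof}
We apply the chain rule for relative entropy, revealing the variables in the following order. First reveal $y_0$. Then, for $i=0,\dots,N-1$:
\begin{enumerate}
\item[(a)] reveal $\omega_{i+1}^-$, and also $g_{i+1}$ if it turns out that $N=i+1$;
\item[(b)] if $i\ge1$, reveal $g_i$.
\end{enumerate}
At the start of stage $i$ we know exactly $\G_i$, and at the end $f$ is determined.

By convexity of entropy and (\ref{keyLSI}), the variable $y_0$ contributes at most $C\nu[|A|^2+\psi(y_0)^{-2}]$. By (\ref{size}) we may use Lemma \ref{local} with $\tau=T_1$. So the steps (a) contribute at most $C\nu[\sum_{i<N}\zeta_i^2+|A|^2]$ in total.

For step (b), let $j=i+1$ if $i+1<N$, and $j=0$ otherwise. Thus key $j$ is the next key around the loop. After a cyclic permutation, (\ref{close}) involves $g_i$ and $g_j$ only through
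$$g_i\,\Theta'_{i+1}\,\delta_a(g_j),\qquad a=\sqrt{s_j/s_i}.$$
Both $a$ and $\Theta'_{i+1}$ have been revealed, and $\Theta'_{i+1}$ is bounded. Put $\eta=\min(1,a)^\ell$. A motion of $g_i$ along a left-invariant field of unit size is cancelled by a motion of $g_j$ along a right-invariant field of size at most $C/\eta$. Integrate by parts in $g_j$, or differentiate $\beta(g_0)$ if $j=0$, as in Lemma \ref{local}. The conditional Lebesgue density $\phi$ of $g_i$ then satisfies
$$\eta^2\int\frac{|\nabla\phi|^2}{\phi}\le C\,\nu\big[\zeta_i^2+\zeta_j^2+|A|_{I_i}^2+|A|_{I_j}^2\ \big|\ \text{revealed variables}\big].$$
The contribution of this step is $\int\phi\log\phi-\int\phi\log\beta$. We bound the first term by (A) and the second by $|\log\beta|\le\zeta^2$. Also $\log(1/\eta)\le C\log L_{i+1}$ if $j=i+1$, and $\log(1/\eta)\le C\log n$ if $j=0$.

Adding all the contributions,
$$\HH\le C\,\nu\Big[|A|^2+\psi(y_0)^{-2}+\zeta_0^2+\sum_{i=1}^N(\zeta_i^2+\log L_i)\Big]+C\log n .$$
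Now use Lemma \ref{book}(iii) with $\eps$ small, and recall that $\HH<\infty$ and $n\ge2$.
\end{proof}

\subsection{Dilations and the number of blocks}

\begin{proposition}\label{count}
For each $\eps>0$ there is $C_\eps$, independent of $F$ and $\lambda$, such that
$z\bar N\le\eps\lambda+C_\eps(\cE(F)+1)$.
\end{proposition}

\begin{proof}
Suppose not. Then for some $\eps$ there are pairs $(F_k,\lambda_k)$ with $z\bar N>\eps\lambda+k(\cE(F)+1)$. We omit the index $k$, and allow constants to depend on $\eps$. By Lemma \ref{book}(i), $\eps\le Cz(1+\log(1/z))$, so $z$ is bounded away from $0$. Lemma \ref{book} then gives, as $k\to\infty$,
\begin{equation}\label{asym}
\bar N\to\infty,\qquad \nu|A|^2+\log n=o(\bar N),\qquad \HH+\nu\Big[\sum_{i=0}^N\zeta_i^2\Big]\le C\bar N .
\end{equation}

{\it Step 1: a stationary limit different from $\PP$.}
By Lemma \ref{book}(ii), the entropy of $\bar\nu$ on $\sigma(\omega_1,\dots,\omega_j)$ is at most $Cj$. So along a subsequence $\bar\nu$ converges setwise on each of these $\sigma$-fields, to a law $\nu_\infty$ on sequences of blocks. The limit is $\vartheta$-invariant, since $\bar\nu$ and its shift differ by at most $2/\bar N$ in total variation.

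The means $\bar\nu(L_1)$ are bounded, so $\log r_1$ is uniformly integrable. Since $r_N\le Kn$,
$$\bar\nu(\log r_1)=\frac{\nu(\log r_N)}{\bar N}\le\frac{\log(Kn)}{\bar N}\to0 .$$
Hence
\begin{equation}\label{neg}
\nu_\infty(\log r_1)\le0 .
\end{equation}
By (\ref{drift}), $\nu_\infty\ne\PP$. The remaining steps show that $\nu_\infty=\PP$.

\smallskip
{\it Step 2: the blocks fill all of time.}
Let $l_R$ be the first $l$ with $\sqrt{r_0}+\dots+\sqrt{r_l}>R$. By (\ref{size}), Lemma \ref{local} applies to $\tau=T_{j\wedge l_R}$ with a constant independent of $j$. Each time lies in at most $j+1$ of the intervals $J$. By convexity, the entropy of $\bar\nu$ on $\F_\tau$ is at most
$$\frac{C_R}{\bar N}\,\nu\Big[\sum_{i<N}\zeta_i^2+(j+1)|A|^2\Big].$$
By (\ref{asym}) and lower semicontinuity, the entropy of $\nu_\infty$ on $\F_\tau$ is bounded uniformly in $j$. Since $\PP(l_R>j)\to0$, it follows that $\nu_\infty(l_R>j)\to0$. Thus $\sum\sqrt{r_l}=\infty$, $\nu_\infty$-almost surely.

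The numbers $\log r_l$ are partial sums of a stationary sequence. If $r_l\to0$, then (E) makes the decay exponential, which we have just excluded. So $T_l\ge r_1+\dots+r_l\to\infty$, $\nu_\infty$-almost surely. Consequently, for each $R$,
\begin{equation}\label{fill}
\lim_{j\to\infty}\lim_{k\to\infty}\bar\nu(T_j\le R)=0 .
\end{equation}
Therefore $\bar\nu\to\nu_\infty$ setwise on $\F_R$. On $\F_R$ the density of $\bar\nu$ is a function of the path alone. The same is then true of the weak $L^1$ limit of these densities, which is the density $f_R$ of $\nu_\infty$.

\smallskip
{\it Step 3: the limit is Brownian motion with a constant drift.}
Let $W$ be a test field on $[0,R]$, and $W_i$ its rescaled copy on $[t_i,t_i+Rs_i]$. Call $i<N$ {\it interior} if this interval lies in $[0,1]$. This depends only on the first $i$ blocks. For interior $i$ the field $W_i$ is tangent to the loop space and does not move $g_0$. Integration by parts, given $y_0$ and the first $i$ blocks, yields
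$$\nu\big[1_{\{i\text{ interior}\}}(d^*W)\circ\vartheta^i\big]=\nu\big[1_{\{i\text{ interior}\}}\langle A,W_i\rangle\big].$$
We have $|\dot W_i|\le C_Ws_i^{-1/2}$. If $\mathcal M$ is the Hardy--Littlewood maximal function of $|\dot A|$, then $|\langle A,W_i\rangle|\le C_W\sqrt{s_i}\,\inf_{I_i}\mathcal M$. The intervals $I_i$ do not overlap, so
$$\sum_{i\text{ interior}}\langle A,W_i\rangle^2\le C_W\int\mathcal M^2dt\le C_W|A|^2 .$$
If $i<N$ is not interior, then for any $j$ either $T_j\circ\vartheta^i\le R$ or $i\ge N-j$. Hence
$$|\bar\nu(d^*W)|\le C_W\Big[\big(\nu|A|^2/\bar N\big)^{1/2}+\bar\nu(T_j\le R)+j/\bar N\Big].$$
By (\ref{asym}) and (\ref{fill}), $\E[f_R\,d^*W]=0$. Lemma \ref{erg} gives $f_R=u(R,\gamma_R)$.

Since $(f_R)$ is a martingale, $u$ is a non-negative solution of $\partial_tu+\frac12\Delta u=0$ on $(0,\infty)\times G$. By (D) there is a probability measure $\pi$ with
$$\nu_\infty=\int\PP^v\,\pi(dv),\qquad \frac{d\PP^v}{d\PP}\Big|_{\F_t}=e^{v\cdot w_t-|v|^2t/2}.$$
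We regard $v=\lim_{t\to\infty}w_t/t$ as a random variable. It satisfies $v\circ\vartheta=\sqrt{r_1}\,v$.

\smallskip
{\it Step 4: the dilation identity.}
For $\Theta\in G$ let $Z_\Theta$ be the vector field that generates the flow $g\mapsto\delta_{e^u}(g\Theta)\Theta^{-1}$. Its divergence is $Q$. Put
$$S(g,\Theta)=Q+Z_\Theta\log\beta(g).$$
For bounded $\Theta$ we have $|S|\le C(1+\zeta)$.

Move every $g_i$, $0\le i<N$, along $Z_{\Theta'_{i+1}}$. This dilates every factor in (\ref{close}). Dilations are automorphisms and fix $0$, so the loop stays closed. Its velocity $V$ is therefore tangent, and $|V|^2\le CN$. Condition on all variables except $g_1,\dots,g_{N-1}$. These have density proportional to $F^2\prod_{i=0}^{N-1}\beta(g_i)$. Integration by parts gives
$$\nu\Big[\sum_{i=0}^{N-1}S(g_i,\Theta'_{i+1})\Big]=Q-\nu\langle A,V\rangle .$$
The right side is $o(\bar N)$ by (\ref{asym}). The sum differs from $\sum_{i=1}^NS(g_i,\Theta_{i+1})$ by at most $C(1+\max_{i\le N}\zeta_i)$, whose mean is $O(\sqrt{\bar N})$. Hence $\bar\nu[S(g_1,\Theta_2)]\to0$. Since $\bar\nu(\zeta_1^2)\le C$, we may pass to the limit:
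\begin{equation}\label{virial}
\nu_\infty[S(g_1,\Theta_2)]=0,\qquad \nu_\infty(\zeta_1^2)<\infty .
\end{equation}

\smallskip
{\it Step 5: the drift vanishes.}
Under $\PP^v$, given $\omega_1^-$ and $\omega_2$, the variable $g_1$ has density proportional to $\beta(g)\exp(\sqrt{r_1}\,v\cdot x(g))$. So the conditional mean of the $V_1$-component of $\nabla\log\beta(g_1)$ is $-\sqrt{r_1}\,v$. By stationarity and (\ref{virial}),
$$\nu_\infty|v|=\nu_\infty(\sqrt{r_1}\,|v|)\le\nu_\infty(\zeta_1)<\infty .$$
Together with (\ref{size}), this makes all the terms below integrable.

We have $Z_\Theta x(g)=x(g)+x(\Theta)$. Integrating by parts in $g_1$, we turn (\ref{virial}) into
$$\nu_\infty\big[\sqrt{r_1}\,v\cdot x(g_1)\big]+\nu_\infty\big[\sqrt{r_1}\,v\cdot x(\Theta_2)\big]=0 .$$
By stationarity the second term equals $\nu_\infty[v\cdot x(\Theta_1)]$. Also $x(\Theta_1)+\sqrt{r_1}\,x(g_1)=w_{T_1}$. Optional stopping at the bounded time $T_1$ now gives
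$$0=\nu_\infty[v\cdot w_{T_1}]=\int|v|^2\,\EE^v[T_1]\,\pi(dv).$$
Since $T_1>0$, the measure $\pi$ is the point mass at $0$. Thus $\nu_\infty=\PP$, which contradicts (\ref{neg}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
We have $\log F^2=\log f+\log z-\log c_n-\log\beta(g_0)$, where $z\le1$ and $c_n$ is bounded below. By Lemma \ref{book}(iii), $\mu[\chi_0F^2\log F^2]\le z\HH+C$. Propositions \ref{entropy} and \ref{count}, together with $\log n\le C+\log\lambda$, give
$$\mu[\chi_0F^2\log_+F^2]\le\eps\lambda+C_\eps(\cE(F)+1)$$
for each $\eps>0$. This is trivial if $z=0$. By rotation of the loop, the same bound holds for every $\chi_a$.

Let $\bar\chi=n^{-1}\sum_a\chi_a$. On $[0,1/2]$ we have $\mu\le CP$. Under $P$ the $\chi_a$ are independent, with values in $[0,1]$ and mean $\alpha$. Hoeffding's inequality gives $\mu(\bar\chi<\alpha/4)\le Ce^{-\alpha^2n/4}\le Ce^{-2\lambda}$. Therefore
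$$\Ent_\mu(F^2)\le\frac4\alpha\,\mu[\bar\chi F^2\log_+F^2]+C\lambda e^{-\lambda},$$
and the result follows.
\end{proof}

\subsection{Removing the supremum norm}

\begin{proposition}\label{defective}
For all $F$ in the domain of $\cE$,
$$\Ent_\mu(F^2)\le C\big(\cE(F)+\mu(F^2)\big).$$
\end{proposition}

\begin{proof}
Take $\eps=1/4$ in Proposition \ref{weak}. By homogeneity and approximation, every bounded non-zero $F$ in the domain satisfies
\begin{equation}\label{hom}
\Ent_\mu(F^2)\le C\big(\cE(F)+\mu(F^2)\big)+\frac14\,\mu(F^2)\log\frac{\|F\|_\infty^2}{\mu(F^2)} .
\end{equation}
Now let $\mu(F^2)=1$. For $j\ge0$ put $F_j=(|F|-2^j)^+\wedge2^j$ and $q_j=\mu(F_j^2)$. Then $\sum q_j\le1$ and $\sum\cE(F_j)\le\cE(F)$. The function $F_j$ vanishes outside a set of measure at most $4^{-j}$, so $\Ent_\mu(F_j^2)\ge jq_j\log4$. On the other hand,
$$q_j\log(4^j/q_j)=2jq_j\log4+q_j\log(4^{-j}/q_j)\le2jq_j\log4+4^{-j}.$$
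So (\ref{hom}) gives $\frac12jq_j\log4\le C(\cE(F_j)+q_j)+4^{-j}$. Summing, $\sum jq_j\le C(\cE(F)+1)$. Finally $4^j\mu(|F|>2^{j+1})\le q_j$, and hence
\[
\mu(F^2\log F^2)\le C+C\sum_j(j+2)q_j\le C(\cE(F)+1).\qedhere
\]
\end{proof}

\section{Logarithmic Sobolev Inequality on Carnot Groups}

\begin{theorem}\label{main}
Let $G$ be a Carnot group, and let $\mu$ be the law of Brownian motion on $G$ conditioned to return to the identity at time $1$. The form $\cE$ is closable, and there is a constant $C$ such that, for all $F$ in the domain of its closure,
$$\Ent_\mu(F^2)\le C\int|\nabla F|^2d\mu,\qquad \var_\mu(F)\le\frac C2\int|\nabla F|^2d\mu .$$
The operator $\mathcal L=\nabla^*\nabla$ has a spectral gap of size at least $2/C$. The semigroup $e^{-t\mathcal L}$ is a contraction from $L^p(\mu)$ to $L^q(\mu)$ whenever $p>1$ and $q-1\le(p-1)e^{4t/C}$.
\end{theorem}

\begin{proof}
By Propositions \ref{irr} and \ref{defective} we may apply (F), which gives the first inequality. Applying it to $1+uF$ and letting $u\to0$ gives the second. Hypercontractivity follows from \cite{Gross75}.
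\end{proof}

\begin{remark}\rm
By scaling, the same constant works for loops of any duration. The theorem also holds for the contractible loops in a compact nilmanifold $\Gamma\backslash G$, with the induced sub-Riemannian structure, because they lift to loops in $G$.
\end{remark}

\begin{remark}\rm
Step 4 of Proposition \ref{count} uses that the end point is fixed by the dilations. We have not proved the inequality for bridges between distinct points, and we have no estimate of $C$ in terms of the rank and the step.
\end{remark}

\end{document}
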